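# Average Coverage at Bayes Length

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study confidence intervals for $n$ linear parameters in a Gaussian model with an arbitrary known covariance matrix. Coverage must be at least $1-\alpha$ on average across the parameters. We show that the credible intervals of *any* prior can be made to meet this requirement, in finite samples and at every parameter value. Let $\rho$ be the root mean squared correlation of the unbiased estimates. The worst-case cost in length over all priors is at least of order $\rho^2$, and at most of order $\log\log(1/\rho)/\sqrt{\log(1/\rho)}$. It therefore vanishes if and only if $\rho\to0$. The main tool is an algorithm that measures the realized coverage of an arbitrary interval procedure by rerunning it on a few perturbed data sets. As an application, we obtain empirical Bayes intervals that are valid in finite samples and asymptotically as short as those of the full-data Bayes oracle, under heteroskedasticity, covariates, and dependence.

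## 1 Introduction

Researchers who estimate many effects at once usually let the estimates borrow from one another. They may use linear shrinkage, a nonparametric prior, a spatial or network model, or a machine learning algorithm. A Bayesian can report intervals that reflect the resulting gain in precision, but their coverage depends on the prior being right. A frequentist who insists on 95% coverage for each effect can shorten the usual interval by only about 15% (Pratt, 1961).

Armstrong, Kolesár and Plagborg-Møller (2022, henceforth AKP) show that much larger gains are possible if coverage is only required on average across the effects. Their baseline intervals accompany linear shrinkage, are valid as $n\to\infty$, and are nearly efficient when the effects are normal. They leave three problems open: validity in finite samples (their Section 5.2), efficiency at every effect distribution under covariates, heteroskedasticity and dependence (Section 5.3), and a full treatment of other settings such as nonparametric regression (Example 6.4).

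Behind these problems lies a more basic question. How much longer than Bayesian credible intervals must average coverage intervals be?

This paper determines when the answer is "asymptotically no longer." The condition involves only the noise: the mean squared correlation between the unbiased estimates must tend to zero. Under this condition the cost vanishes uniformly over all priors on the whole parameter vector. The prior need not be exchangeable, smooth, or of bounded support, and it may make the effects arbitrarily dependent. If the condition fails, the cost stays positive even for Gaussian priors. Even then the obstruction is low-dimensional. For every covariance matrix, the cost is uniformly small among priors that are flat along a large fixed number of principal components.

These results come from a theorem that involves no prior. Take any procedure, however discontinuous or overfitted. We show that the fraction of its intervals that cover *in the observed sample* can be estimated from that same sample, up to a small widening of the endpoints. One can then check many procedures and report the shortest that passes. This solves the three problems above in the Gaussian model.

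The results have two main limitations. First, we assume exact normality and a known covariance matrix, whereas AKP need only approximately normal marginals. Second, the rates are logarithmic, which is unavoidable in the worst case, and our constants are chosen to keep the proofs short. Coverage holds for every $n$, but the length bounds are not informative at the sample sizes of applications.

Average coverage goes back to Wahba (1983) and Nychka (1988), and empirical Bayes (EB) intervals were developed by Morris (1983). Recent nonparametric EB intervals are due to Xie (2026), Kim and Sen (2026), and Han and Zhang (2026). Section 5 discusses this work and the sources of our techniques.

Section 2 explains the idea for independent observations. Section 3 gives the model and the algorithm, and Section 4 the main results. Section 5 compares other approaches, and Section 6 covers extensions. All proofs are in the appendices.

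## 2 Simple example

This section is informal. Let $Y\sim N(\theta,I_n)$, and suppose we want the fraction of units with $\theta_i\in C_i(Y)$. If the intervals did not depend on $Y$, this would be a deconvolution problem, solvable up to a blurring of the endpoints of roughly $1/\sqrt{\log n}$. The difficulty is that the intervals were fitted to the same noise.

A familiar remedy is to add noise to the data, run the procedure on the noisier copy, and validate it with the information withheld. But this evaluates the procedure at a different noise level, and even a Bayes procedure can deteriorate abruptly when the noise increases slightly. It also says nothing directly about the intervals computed from $Y$ itself.

We address the first problem by adding noise to only $m$ randomly chosen coordinates. If $m=o(\sqrt n)$, the perturbed vector has nearly the same distribution as $Y$ in total variation, so no procedure can tell the difference. Since we know where the noise went, we hold a validation sample of size $m$. This sample over-represents units with large errors, but in a known way that reweighting can undo.

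For the second problem we repeat the perturbation, producing a chain $Y=U_0,U_1,U_2,\dots$. Coverage can be validated at every point of the chain except the first. However, smoothed coverage is a linear function of one unknown vector that is common to all the points. An online regression run backward along the chain must therefore predict it well at most points. The chain is nearly stationary, so if its length is random, the prediction at $U_0$ is about as good as a typical one.

## 3 Implementation

### 3.1 Model and coverage criteria

We observe $W\sim N(\mu,I_d)$, where $\mu\in\mathbb R^d$ is unrestricted. The parameters of interest are $\theta_i=a_i'\mu$, $i=1,\dots,n$, for known vectors with $\|a_i\|\le1$. Their unbiased estimates are $Y_i=a_i'W$. Define

$$
\rho^2=\max\Big\{\frac1n,\ \frac1{n^2}\sum_{i,l}(a_i'a_l)^2\Big\}.
$$

Every Gaussian linear model with known covariance and estimable parameters takes this form after whitening and rescaling. Examples include regression coefficients, two-way fixed effects, and all pairwise contrasts. If each parameter is measured in units of its standard error, then $\|a_i\|=1$ and $\rho$ is the root mean squared correlation of the $Y_i$. Independent estimates have $\rho=n^{-1/2}$.

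A *procedure* $C$ is any Borel map from $W$ to $n$ closed intervals $C_i$. Write $C\oplus\varepsilon$ for the procedure that widens each interval by $\varepsilon$ at both ends. Fix $\alpha\in(0,1)$, and define the realized coverage, the average length, and the coverage shortfall:

$$
\operatorname{cvg}(C)=\frac1n\sum_i 1\{\theta_i\in C_i\},\qquad
\operatorname{len}(C)=\frac1n\sum_i|C_i|,\qquad
\operatorname{sh}(C)=(1-\alpha-\operatorname{cvg}(C))_+ .
$$

The procedure has *average coverage* if

$$
E_\mu\operatorname{cvg}(C)\ge1-\alpha\quad\text{for every }\mu\in\mathbb R^d. \tag{1}
$$

Our bounds use the decreasing function

$$
r(D)=\frac{\log\log(D+2000)}{\sqrt{\log(D+2000)}},\qquad D>0.
$$

### 3.2 Baseline algorithm

The input is a list of procedures $C^1,\dots,C^M$. Set $D=1/(\rho\log 2M)$ and

$$
T=\sqrt{(\log D)_+/32},\quad m=\lceil\sqrt D\log2M\rceil,\quad B=\lceil T^6\rceil .
$$

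If $T<7$, the algorithm returns zeros. Otherwise put $q=\lceil\log T\rceil+1$ and $\eta=2eq/T$. Let $K(t)$ be the probability density proportional to $(\sin y/y)^{2q}$, where $y=Tt/(2q)$. For $x\in\mathbb R^d$, define

$$
I_{ji}(x)=\big(C_i^j(x)\cap[a_i'x-T,\ a_i'x+T]\big)\oplus\eta,
\qquad \psi_{ji}(\cdot\,;x)=1_{I_{ji}(x)}*K .
$$

An empty interval stays empty when widened. Each $I_{ji}$ has length at most $3T$. Finally, let $v_i=2+\|a_i\|^2$ and $w_i(t)=\sqrt{2/v_i}\,e^{t^2/(2v_i)}$.

1. **Perturb.** Draw $N$ uniformly from $\{0,\dots,B-1\}$. Set $U_0=W$ and
$$U_b=U_{b-1}+\sum_{k=1}^m\zeta_{bk}\,a_{J_{bk}},\qquad b=1,\dots,N,$$
where the $J_{bk}$ are uniform on $\{1,\dots,n\}$, $\zeta_{bk}\sim N(0,1/2)$, and all draws are independent.

2. **Validate.** For each $b\ge1$, let $g_{ji}(t)=\psi_{ji}(t;U_b)/w_i(a_i'U_b-t)$, with Fourier transform $\hat g_{ji}(\omega)=\int g_{ji}(t)e^{-\mathrm i\omega t}dt$. Put
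$$h_{ji}(y)=\frac1{2\pi}\int_{-2T}^{2T}\hat g_{ji}(\omega)\,e^{\mathrm i\omega y+v_i\omega^2/2}\,d\omega .$$
Let $y_{bj}$ be the average of $h_{jJ}(a_J'U_b-v_J\zeta)$ over the $m$ pairs $(J,\zeta)$ of round $b$, clipped to $[0,1]$.

3. **Learn.** Start from functions $p_1=\dots=p_n=0$ on $\mathbb R$. For $b=N,\dots,1$, find the $j$ whose residual $y_{bj}-n^{-1}\sum_i\int_{I_{ji}(U_b)}p_i$ is largest in absolute value. Add this residual, divided by $3T$, to each $p_i$ on $I_{ji}(U_b)$.

4. **Report** $\hat c_j=n^{-1}\sum_i\int_{I_{ji}(W)}p_i$, clipped to $[0,1]$.

**Remark 3.1 (Black-box use).** Each procedure is evaluated $O(\log^3 n)$ times. Nothing else about it is used.

**Remark 3.2 (Randomization).** Averaging $\hat c_j$ over the auxiliary draws gives a function of $W$ alone, and this preserves Theorem 4.1 below. We use the averaged version afterward, so our intervals are not randomized.

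## 4 Main results

Below, $A$ is a universal constant. The positive constants $A_\alpha$ and $c_\alpha$ depend only on $\alpha$ and may differ between statements.

### 4.1 Measuring realized coverage

**Theorem 4.1.** *Let $C^1,\dots,C^M$ be any procedures, and let $\varepsilon=A\,r(D)$ with $D=1/(\rho\log2M)$. For every $\mu$ there is a random variable $\Delta\ge0$ with $E_\mu\Delta\le\varepsilon^2$ such that*

$$
\operatorname{cvg}(C^j)-\Delta\ \le\ \hat c_j\ \le\ \operatorname{cvg}(C^j\oplus\varepsilon)+\Delta
\qquad\text{for all }j. \tag{2}
$$

The coverage in (2) is that of the intervals computed from the unperturbed data. The list may be long. With independent estimates, $\varepsilon\to0$ whenever $\log M=o(\sqrt n)$.

### 4.2 Coverage in finite samples

Reporting the shortest procedure that passes this check gives the following result.

**Theorem 4.2.** *For any procedures $C^1,\dots,C^M$ there is a procedure $C^*$ that satisfies (1) and has $\operatorname{len}(C^*)\le A_\alpha$. Moreover, for every $\mu$, with probability at least $1-A_\alpha r(D)$,*

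$$
\operatorname{cvg}(C^*)\ge1-\alpha
\quad\text{and}\quad
\operatorname{len}(C^*)\le\min_j\{\operatorname{len}(C^j)+A_\alpha\operatorname{sh}(C^j)\}+A_\alpha r(D).
$$

Thus $C^*$ is always valid, and it is almost as short as any candidate that happens to cover in the sample at hand.

### 4.3 The cost of average coverage

Let $\Pi$ be any prior on $\mathbb R^d$. Call $C$ *$\Pi$-credible* if $E_\Pi[\operatorname{cvg}(C)\mid W]\ge1-\alpha$ almost surely. Define

$$
L(\Pi)=\inf_{C\ \Pi\text{-credible}}E_\Pi\operatorname{len}(C),
\qquad
L^{AC}(\Pi)=\inf_{C\text{ satisfies (1)}}E_\Pi\operatorname{len}(C).
$$

The Bayes benchmark $L(\Pi)$ uses the posterior given all the data, and it may allocate credibility unevenly across units. In particular, it is no larger than the expected average length of the shortest $1-\alpha$ credible intervals.

**Theorem 4.3.**

*(i) For every $\Pi$ there is a procedure $C^*$ that satisfies (1), has $P_\mu(\operatorname{cvg}(C^*)<1-\alpha)\le A_\alpha r(1/\rho)$ for all $\mu$, and obeys*
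$$E_\Pi\operatorname{len}(C^*)\le L(\Pi)+A_\alpha r(1/\rho).$$

*(ii) If $P_\mu(\operatorname{cvg}(C)<1-\alpha)\le\beta$ for all $\mu$, then for every $\Pi$,*
$$E_\Pi\operatorname{len}(C)\ge L(\Pi)-A_\alpha(\beta+\rho).$$

*(iii) In every model with $\|a_i\|=1$ for all $i$,*
$$
c_\alpha\,\rho^2\ \le\ \sup_\Pi\{L^{AC}(\Pi)-L(\Pi)\}\ \le\ A_\alpha\,r(1/\rho). \tag{3}
$$
*The lower bound holds already for a Gaussian prior.*

*(iv) If $W=Y\sim N(\theta,I_n)$ and $n$ is large, the supremum in (3) is at least $c_\alpha/\sqrt{\log n}$.*

By (3), along any sequence of standardized models and at any fixed level, the cost of average coverage vanishes uniformly over priors if and only if $\rho\to0$. When it does, parts (i) and (ii) identify $L(\Pi)$, prior by prior, as the asymptotically optimal length among intervals that cover a fraction $1-\alpha$ of the parameters with probability tending to one. Part (iv) shows that the upper bound in (3) is sharp in its dependence on $\rho$, apart from the iterated logarithm.

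### 4.4 Unknown effect distribution

Suppose that $Y\sim N(\theta,\Sigma)$, with $\Sigma_{ii}\le1$ and $(\Sigma^{-1})_{ii}\le\kappa^2$. This is our model with $W=\Sigma^{-1/2}Y$ and $a_i'a_l=\Sigma_{il}$. Unit $i$ has covariates $x_i\in\mathbb R^p$ with $\|x_i\|\le1$. It belongs to one of a fixed number of known groups, which may be formed from the covariates or the standard errors.

Let $\mathcal P$ contain all priors of the form $\theta_i=x_i'\delta+e_i$ with $\|\delta\|\le\kappa$. Here the $e_i$ are independent, identically distributed within groups, and satisfy $E\exp(e_i^2/\kappa^2)\le2$. Their distributions may be discrete or singular.

**Theorem 4.4.** *For $n\ge3$ there is a single procedure $C^*$ that satisfies (1) and obeys*

$$
\sup_{\Pi\in\mathcal P}\{E_\Pi\operatorname{len}(C^*)-L(\Pi)\}\le A'\,r\Big(\frac1{\rho\log^3n}\Big),
$$

*where $A'$ depends only on $\alpha$, $\kappa$, $p$, and the number of groups.*

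The right side vanishes if $\rho\log^3n\to0$. The class $\mathcal P$ matters only for length, since coverage holds at every fixed $\theta$. The construction searches over a net of priors and is not computationally practical.

## 5 Comparison with other approaches

### 5.1 Nonparametric empirical Bayes intervals

Xie (2026) estimates posterior quantiles for independent observations and shows that the coverage error is logarithmic. Kim and Sen (2026) estimate length-optimal sets under a smoothed prior. Chen, Deb and Ignatiadis (2026) prove that EB credible intervals have asymptotically correct average coverage when the prior density is bounded above and below. These results assume a common distribution for the effects and reach the nominal level in the limit. Zheng, Zhou and Zhu (2026) obtain finite-sample marginal coverage for exchangeable units by inverting conformal prediction sets.

The closest work under dependence is Han and Zhang (2026). They estimate the prior by composite likelihood, and their intervals use the posterior of $\theta_i$ given $Y_i$ alone. They show by example that coordinatewise rules can stay a constant away from the full-data oracle in mean squared error. The full-data oracle is the benchmark in Theorem 4.4. Their effective sample size $n_*$ is $n$ divided by the largest eigenvalue of the correlation matrix. In standardized units $1/n_*\le\rho\le n_*^{-1/2}$, so (3) shows that $n_*\to\infty$ is also the exact condition for our problem, over all priors.

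### 5.2 Evaluating a given estimator

Stein's (1981) risk estimate and its refinements (Bellec and Zhang, 2021) require differentiability. The coupled bootstrap of Oliveira, Lei and Tibshirani (2021) allows any estimator, and targets its expected squared error at an inflated noise level. Wainwright (2025) bounds squared error by refitting, under a non-expansiveness condition. Theorem 4.1 needs only measurability, and it targets realized coverage.

### 5.3 Sources of the techniques

Validation by added noise is the idea behind randomized selective inference and data fission (Tian and Taylor, 2018; Leiner et al., 2025). The second-moment calculation showing that sparse perturbations are undetectable is standard (Ingster and Suslina, 2003). Step 2 uses Fourier deconvolution (Carroll and Hall, 1988), with a kernel of the kind used in smoothing inequalities (Zolotarev, 1971).

Step 3 is the Widrow–Hoff rule, analyzed as in Cesa-Bianchi, Long and Warmuth (1996). Using online learning to answer linear queries from a synthetic distribution follows Hardt and Rothblum (2010). The net in Theorem 4.4 uses local moment matching (Han, Jiao and Weissman, 2018). What we add is the reweighted validation sample under arbitrary correlation, and the stationarity argument that carries its information back to the original data.

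## 6 Extensions

### 6.1 Strong dependence

Let $S=n^{-1}\sum_ia_ia_i'$, and let $P$ project onto its $k$ leading eigenvectors, where $1\le k\le\min(n,d)$. Put $V=(I-P)W$. Consider a prior that is flat in $P\mu$ and gives $(I-P)\mu$ an arbitrary distribution $\Pi$.

The posterior of $\theta_i-a_i'PW$ then depends only on $V$. It therefore suffices to consider credible intervals of the form

$$
C_i(W)=a_i'PW+F_i(V), \tag{4}
$$

where $F_i(V)$ is an interval. Let $L_k(\Pi)$ be the infimum of expected length among credible procedures of this form.

**Theorem 6.1.** *In every model and for every $\Pi$, some procedure of the form (4) satisfies (1) and has expected length at most $L_k(\Pi)+A_\alpha r(\sqrt k)$.*

No condition on the correlations is needed, and the bound does not depend on $n$ or $d$.

### 6.2 Intervals centered at any estimator

For an estimator $\hat\theta(W)$, let $\chi^\circ(\gamma)$ be the empirical $\gamma$-quantile of the unobserved errors $|\hat\theta_i-\theta_i|$. Set $\chi^\circ(\gamma)=\infty$ for $\gamma>1$.

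**Corollary 6.2.** *For every measurable $\hat\theta$ there is a critical value $\hat\chi(W)$ such that the intervals $\hat\theta_i\pm\hat\chi$ satisfy (1). Let $\varepsilon=A_\alpha r(1/\rho)$. For every $\mu$, with probability at least $1-\varepsilon$,*

$$
\chi^\circ(1-\alpha)\le\hat\chi\le\chi^\circ(1-\alpha+\varepsilon)+\varepsilon ,
$$

*where the upper bound is asserted when $\chi^\circ(1-\alpha+\varepsilon)\le1/\rho$.*

**Example 6.3 (Nonparametric regression).** Let $W_i=f(i/n)+Z_i$, with independent standard normal errors and $f$ Lipschitz with constant 1. Divide the design into bins of between $b$ and $2b$ consecutive points, where $b=\lceil n^{2/3}(\log n)^{-1/2}\rceil$. Let $\theta_i$ be $\sqrt b$ times the mean of $f$ over the bin of $i$. Then $\|a_i\|\le1$ and $\rho^2\le2b/n$.

Apply the corollary, divide by $\sqrt b$, and widen by the bias bound $2b/n$. Both $2b/n$ and $\varepsilon/\sqrt b$ are $o(n^{-1/3})$. Hence every estimator of $f$ has a band with finite-sample average coverage at the design points. With probability tending to one, its half-width is at most the realized $(1-\alpha+o(1))$-quantile of the estimator's errors plus $o(n^{-1/3})$, provided that quantile is below $n^{-1/6}$.

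## Appendix A: Proof of Theorem 4.1

If $T<7$, take $\Delta=1$ and choose $A$ so large that $\varepsilon\ge1$. From now on $T\ge7$. Note that $D=e^{32T^2}$ and $m\rho\le3D^{-1/2}$. Define the smoothed coverage

$$\Psi_j(x)=\frac1n\sum_i\psi_{ji}(\theta_i;x)\in[0,1].$$

### A.1 Smoothing

The Fourier transform of $K$ vanishes outside $[-T,T]$, so $\int K^2\le T/\pi$. We have $(\sin y/y)^{2q}\ge2/3$ on $|y|\le q^{-1/2}$, while its integral over $|y|>e$ is at most $2e^{1-2q}/(2q-1)$. Hence $K$ puts mass at most $5e^{-2q}\le T^{-2}$ outside $[-\eta,\eta]$. It follows that

$$
\operatorname{cvg}(C^j)-T^{-2}-\frac1n\sum_i1\{|Y_i-\theta_i|>T\}\ \le\ \Psi_j(W)\ \le\ \operatorname{cvg}(C^j\oplus2\eta)+T^{-2}.
$$

For large $A$ we have $2\eta\le\varepsilon$. So (2) holds with

$$\Delta=\max_j|\hat c_j-\Psi_j(W)|+T^{-2}+\frac1n\sum_i1\{|Y_i-\theta_i|>T\}.$$

The last term has mean at most $e^{-T^2/2}$, and $T^{-2}=O(r(D)^2)$. It remains to prove

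$$
E_\mu\max_j|\hat c_j-\Psi_j(W)|=O(T^{-2}). \tag{5}
$$

### A.2 The validation sample

Consider one round, $U=W+\sum_{k\le m}u_k$ with $u_k=\zeta_ka_{J_k}$. Write $x=U-\mu$ and $R(x)=n^{-1}\sum_iw_i(a_i'x)$.

**Lemma A.1.** *(a) The laws of $U$ and $W$ are within $m\rho/4$ in total variation.*

*(b) The law of $(U,(J_k,\zeta_k)_{k\le m})$ is within $m\rho$ of a law $P^\circ$ with the following properties. First, $U\sim N(\mu,I)$. Second, given $U$, the pairs are i.i.d., with*

$$
P^\circ(J=i\mid U)=\frac{w_i(a_i'x)}{nR(x)},\qquad
a_i'U-v_i\zeta\ \big|\ (U,J=i)\ \sim\ N(\theta_i,v_i).
$$

*Proof.* Let $\nu$ be the law of one pair and $\phi$ the $N(0,I)$ density. Completing the square gives $\int e^{u'x-\|u\|^2/2}d\nu=R(x)$. So $R$ is the likelihood ratio produced by a single perturbation. For independent $u,\tilde u$,

$$
\int R^2\phi=Ee^{u'\tilde u}=\frac1{n^2}\sum_{i,l}\big(1-(a_i'a_l)^2/4\big)^{-1/2}\le1+\rho^2/6 .
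$$

Thus $\int(R-1)_+\phi\le\rho/4$. Convolution does not increase total variation, so the triangle inequality gives (a).

Define $P^\circ$ by the density $\phi(x)\prod_k\{e^{u_k'x-\|u_k\|^2/2}/R(x)\}$ with respect to $dx\,d\nu^m$. Completing the square again, $J$ has the stated conditional law, and $\zeta\mid(x,J=i)\sim N(a_i'x/v_i,1/v_i)$. This gives the stated properties.

The true law $P$ has density $\phi(x-\sum_ku_k)$. Hence $dP/dP^\circ=R^me^{-\Gamma}$, where $\Gamma=\sum_{k<l}u_k'u_l$. Therefore

$$
\mathrm{TV}(P,P^\circ)=E_P(1-R^{-m}e^{\Gamma})_+\le E_P|\Gamma|+E_P\min\{1,m(R-1)_+\}.
$$

The terms of $\Gamma$ are orthogonal under $P$, so $E_P\Gamma^2\le m^2\rho^2/8$. By (a), the last expectation is at most $m\rho/4+m\int(R-1)_+\phi\le m\rho/2$. The sum is below $m\rho$. ∎

**Lemma A.2.** *For $1\le b\le B$, the error $\xi_b=\max_j|y_{bj}-\Psi_j(U_b)|$ satisfies $E\xi_b=O(T^{-4})$.*

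*Proof.* Since $\xi_b\le1$, Lemma A.1 lets us work under $P^\circ$ at a cost of $Bm\rho$. Here part (a) is applied to the earlier rounds and part (b) to round $b$.

We have $|\hat g_{ji}|\le\int1/w_i\le3\sqrt\pi$, so $|h_{ji}|\le4Te^{6T^2}$. For $X\sim N(\theta_i,v_i)$, the mean $Eh_{ji}(X)$ is the Fourier inversion integral of $g_{ji}$ at $\theta_i$, truncated to $[-2T,2T]$.

To bound the truncation error, note that $\hat\psi_{ji}$ is bounded by $3T$ and supported on $[-T,T]$. Also $1/w_i(t)=\sqrt{v_i/2}\,Ee^{\mathrm i\Omega t}$, where $\Omega\sim N(0,1/v_i)$. Frequencies of the product beyond $2T$ require $|\Omega|>T$, which has probability at most $e^{-T^2}$. Hence

$$|Eh_{ji}(X)-g_{ji}(\theta_i)|\le2T^2e^{-T^2}.$$

The weights $w_i$ in $g_{ji}$ cancel those in the law of $J$, so

$$E^\circ[g_{jJ}(\theta_J)\mid U]=\Psi_j(U)/R .$$

After clipping to $[0,1]$, this differs from $\Psi_j(U)$ by at most $|R-1|$, whose mean is at most $\rho$. Given $U$, Hoeffding's lemma bounds the expected maximal sampling error over $j$ by $4Te^{6T^2}\sqrt{2\log(2M)/m}\le6Te^{-2T^2}$. Altogether,

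$$E\xi_b\le Bm\rho+\rho+2T^2e^{-T^2}+6Te^{-2T^2}=O(T^{-4}).\qquad∎$$

### A.3 Returning to the original data

Equip $n$-tuples of functions with the inner product $\langle f,p\rangle=n^{-1}\sum_i\int f_ip_i$. Put $f=(K(\cdot-\theta_i))_i$ and $G_j(x)=(1_{I_{ji}(x)})_i$. Then

$$\Psi_j(x)=\langle G_j(x),f\rangle,\qquad \|f\|^2\le T/\pi,\qquad \|G_j(x)\|^2\le3T.$$

First run the algorithm on a chain of length $B$. Let $p^{(b)}$ be the state just before round $b$ is processed. It depends only on rounds $b+1,\dots,B$. Let

$$e_b=\max_j|\langle G_j(U_b),f-p^{(b)}\rangle|.$$

For the index $j$ chosen in round $b$, let $\hat t_b$ be its residual and let $t_b=\langle G_j(U_b),f-p^{(b)}\rangle$. Then $|\hat t_b-t_b|\le\xi_b$, and the choice of $j$ gives $e_b\le|t_b|+2\xi_b$. The update satisfies

$$
\|p^{(b-1)}-f\|^2-\|p^{(b)}-f\|^2\le\frac{\hat t_b^2-2t_b\hat t_b}{3T}\le\frac{\xi_b^2-t_b^2}{3T}.
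$$

Summing over $b$ gives $\sum_bt_b^2\le T^2+\sum_b\xi_b^2$. Since $B\ge T^6$ and $\xi_b\le1$, Lemma A.2 and the Cauchy–Schwarz inequality yield $B^{-1}\sum_bEe_b=O(T^{-2})$.

Now $e_b$ is exactly the unclipped error of the algorithm with chain length $B-b$, applied to the data $U_b$. The later increments are independent of $U_b$ and have the same law in every round. By Lemma A.1(a), the law of $U_b$ is within $Bm\rho$ of that of $W$. The clipped error is at most one, and $B-N$ is uniform on $\{1,\dots,B\}$. Therefore

$$
E_\mu\max_j|\hat c_j-\Psi_j(W)|\le\frac1B\sum_bEe_b+Bm\rho=O(T^{-2}).
$$

This is (5). ∎

## Appendix B: Coverage and upper bounds

From here on, constants in $O(\cdot)$ may depend on $\alpha$. We use two elementary facts. For $D=1/(\rho\log2M)$, we have $\rho=O(r(D))$. And $r(D')=O(r(D))$ whenever $D'\ge cD/\log(D+2000)$ for a fixed $c>0$.

Let $s^2=n^{-1}\sum_i(Y_i-\theta_i)^2$. Then $Es^2\le1$ and $\operatorname{var}(s^2)\le2\rho^2$.

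### B.1 Proof of Theorem 4.2

Let $C^0_i=Y_i\pm2/\sqrt\alpha$ and $Q=\lceil\log(D+2000)\rceil$. Divide the units into $Q$ blocks with boundaries $\lfloor nb/Q\rfloor$. For each $j$ and each cyclic run of $\ell\in\{0,\dots,Q\}$ consecutive blocks, form a *hybrid* that uses $C^0$ on the run and $C^j$ elsewhere.

Apply Theorem 4.1 to these $MQ(Q+1)$ hybrids. The resulting $\varepsilon$ is $O(r(D))$, and by enlarging $A$ we may assume $\varepsilon\ge2\rho^2$. If $\varepsilon>\alpha/4$, report the usual intervals $Y_i\pm z_{1-\alpha/2}$. They satisfy (1), and the probability statement is vacuous for large $A_\alpha$.

Otherwise, call a hybrid *certified* if its $\hat c$ is at least $1-\alpha+3\varepsilon$. Let $C^*$ be the shortest among $C^0$ and the certified hybrids widened by $\varepsilon$.

*Coverage.* The event $\mathcal E=\{\Delta\le\varepsilon,\ s^2\le2\}$ has probability at least $1-2\varepsilon$, by the Markov and Chebyshev inequalities. On $\mathcal E$ we have $\operatorname{cvg}(C^0)\ge1-\alpha s^2/4\ge1-\alpha/2$. Together with (2), this gives $\operatorname{cvg}(C^*)\ge1-\alpha+2\varepsilon$ on $\mathcal E$. Taking expectations proves (1).

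*Length.* Work on $\mathcal E$, fix $j$, and let $\pi=2(\operatorname{sh}(C^j)+4\varepsilon)/\alpha$. If $\pi>1$, the claimed bound follows from $\operatorname{len}(C^*)\le4/\sqrt\alpha$. Otherwise take $\ell=\lceil Q\pi\rceil$. Each unit lies in exactly $\ell$ of the $Q$ runs of that length, so the corresponding hybrids have mean coverage

$$
(1-\ell/Q)\operatorname{cvg}(C^j)+(\ell/Q)\operatorname{cvg}(C^0)\ \ge\ 1-\alpha-\operatorname{sh}(C^j)+\pi\alpha/2=1-\alpha+4\varepsilon .
$$

By (2), one of them is certified. Its run has at most $n\ell/Q+1$ units, so

$$\operatorname{len}(C^*)\le\operatorname{len}(C^j)+\frac4{\sqrt\alpha}\Big(\pi+\frac1Q+\frac1n\Big)+2\varepsilon.\qquad∎$$

Define the bounded loss $\Lambda(C)=\min\{A_\alpha,\ \operatorname{len}(C)+A_\alpha\operatorname{sh}(C)\}$. The theorem implies that, for every prior,

$$
E_\Pi\operatorname{len}(C^*)\le\min_jE_\Pi\Lambda(C^j)+O(r(D)). \tag{6}
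$$

### B.2 Proof of Theorem 4.3(i)

**Lemma B.1.** *If $C$ is $\Pi$-credible and $\varepsilon=A\,r(1/\rho)$, then $E_\Pi\operatorname{sh}(C\oplus\varepsilon)\le2\varepsilon^2$.*

*Proof.* Apply Theorem 4.1 with $M=1$. The right inequality in (2) gives $\operatorname{sh}(C\oplus\varepsilon)\le(1-\alpha-\hat c)_++\Delta$. Since $\hat c$ is a function of $W$, the left inequality gives

$$1-\alpha-\hat c\le E_\Pi[\operatorname{cvg}(C)-\hat c\mid W]\le E_\Pi[\Delta\mid W].$$

Taking expectations proves the claim. ∎

Choose a $\Pi$-credible $C$ with $E_\Pi\operatorname{len}(C)\le L(\Pi)+1/n$. Apply Theorem 4.2 to the single candidate $C\oplus\varepsilon$, and use (6) and Lemma B.1. ∎

### B.3 Proof of Theorem 4.4

We may assume that $n$ is large. Let $h=(\log n)^{-1/2}\le1/\kappa$. Cover $[-\kappa\sqrt{2\log n},\ \kappa\sqrt{2\log n}]$ by $O(\log n)$ disjoint cells $c$ of width $h$, with left endpoints $t_c$. Under any $\Pi\in\mathcal P$, all the $e_i$ fall in these cells with probability at least $1-2/n$.

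For each group distribution $G$, define the local moments

$$m_{ck}=\int_c\big((e-t_c)/h\big)^k\,dG(e).$$

Sort the priors into classes by rounding the coordinates of $\delta$, and all $m_{ck}$ with $0\le k<10\log n$, to multiples of $n^{-3}$. The number $M$ of classes satisfies $\log M=O(\log^3n)$.

We claim that for $\Pi$ and $\Pi'$ in the same class, the joint laws of $W$ and the $n$ cell labels are within $O(1/n)$ in total variation. Replacing $\delta$ by $\delta'$ shifts $W$ by a vector of norm $O(n^{-2})$. Discarding the mass outside the cells costs $O(1/n)$.

It remains to replace the distributions of the $e_i$, one at a time. Fix the other effects and the cell $c$ of $e_i$. Moving $e_i$ from $t_c$ to $e$ shifts the mean of $W$, in a fixed direction, by

$$u=(\Sigma^{-1})_{ii}^{1/2}(e-t_c)\le(e-t_c)/h .$$

The likelihood ratio of this shift is $\sum_kH_k(Z)u^k/k!$. Here $Z$ is standard normal, and the Hermite polynomials satisfy $E|H_k(Z)|\le\sqrt{k!}$. So one replacement changes the joint law in $L^1$ by at most

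$$
\sum_c\sum_{k\ge0}\frac{|m_{ck}-m'_{ck}|}{\sqrt{k!}}\le O(n^{-3}\log n)+\sum_{k\ge10\log n}\frac2{\sqrt{k!}}=O(n^{-2}).
$$

Summing over $i$ proves the claim.

In each class choose a prior $\Pi'$ and a $\Pi'$-credible procedure $C'$ whose expected length is within $1/n$ of the infimum of $L$ over the class. Use $C'\oplus(\varepsilon+4h)$ as that class's candidate, with $\varepsilon$ as in Lemma B.1.

Let $\Pi$ be any prior in the class. Put $\tilde\theta_i=x_i'\delta'+t_{c(i)}$, where $c(i)$ is the cell of $e_i$. This is a function of the labels, and it lies within $2h$ of $\theta_i$ under both priors. The shortfall of the candidate for $\theta$ is thus at most that of $C'\oplus(\varepsilon+2h)$ for $\tilde\theta$. The latter depends only on $W$ and the labels, and under $\Pi'$ it is at most $\operatorname{sh}(C'\oplus\varepsilon)$.

Since $\Lambda$ is bounded, the claim and Lemma B.1 give

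$$E_\Pi\Lambda(C'\oplus(\varepsilon+4h))\le L(\Pi)+O(\varepsilon+h).$$

Finally, $h=O(r(D))$ because $\rho\ge n^{-1/2}$. Now apply (6). ∎

### B.4 Proof of Theorem 6.1

Let $b_i=(I-P)a_i$. The ordered eigenvalues $\lambda_l$ of $S$ sum to at most one, so

$$n^{-2}\sum_{i,i'}(b_i'b_{i'})^2=\sum_{l>k}\lambda_l^2\le1/k.$$

The model with parameters $b_i'\mu$ therefore has $\rho\le k^{-1/2}$.

The vector $Z=P(W-\mu)\sim N(0,P)$ is independent of $V$. An interval of the form (4) covers $\theta_i$ exactly when $b_i'\mu\in F_i(V)+a_i'Z$. The latter intervals form a procedure for the data $V+Z\sim N((I-P)\mu,I)$.

Apply Theorem 4.1 in that model and integrate over $Z$, whose distribution is known. This gives statistics that depend only on $V$ and satisfy (2) with $E_\mu[\operatorname{cvg}\mid V]$ in place of $\operatorname{cvg}$.

The intervals $C^0$ and all the hybrids have the form (4). Also, $E_\mu[s^2\mid V]$ has mean at most one and variance $2n^{-2}\sum_{i,i'}(b_i'b_{i'})^2$. The argument of B.1 therefore applies with these conditional quantities, and it yields (1).

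Under the flat prior, the posterior of $Z$ equals its sampling distribution. Credibility thus means that $E_\Pi[\operatorname{cvg}\mid V]\ge1-\alpha$. The argument of B.2, conditioning on $V$, gives the length bound. ∎

### B.5 Proof of Corollary 6.2

Apply Theorem 4.1 to the procedures $\hat\theta_i\pm\chi$ for $\chi\in\{0,\rho,\dots,\lceil\rho^{-2}\rceil\rho\}$. Its accuracy is $\varepsilon_0=O(r(1/\rho))$. If $\varepsilon_0>\alpha/4$, set $\hat\chi=\max_i|\hat\theta_i-Y_i|+z_{1-\alpha/2}$.

Otherwise, let $\hat\chi$ be $\varepsilon_0$ plus the smallest grid point with $\hat c\ge1-\alpha+3\varepsilon_0$. If there is no such point, use $\max_i|\hat\theta_i-Y_i|+2/\sqrt\alpha$. Coverage follows as in B.1. On $\mathcal E$, every grid point at or above $\chi^\circ(1-\alpha+4\varepsilon_0)$ qualifies, which gives the upper bound. ∎

## Appendix C: Lower bounds

### C.1 Proof of Theorem 4.3(ii)

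The claim follows from the next lemma, since $E_\Pi\operatorname{sh}(C)\le\beta$.

**Lemma C.1.** *For every $C$ and $\Pi$,*
$$L(\Pi)\le E_\Pi\operatorname{len}(C)+O\big(E_\Pi\operatorname{sh}(C)+\rho\big).$$

*Proof.* Let $\bar s^2=E_\Pi[s^2\mid W]$ and $t=E_\Pi[\operatorname{sh}(C)\mid W]$. The posterior coverage of $C$ is at least $1-\alpha-t$. By Markov's inequality, that of the intervals $Y_i\pm\bar s\sqrt{2/\alpha}$ is at least $1-\alpha/2$.

When the posterior coverage of $C$ is below $1-\alpha$, substitute these intervals for the $\lceil n\min(1,2t/\alpha)\rceil$ units that gain the most posterior probability. The result is credible. The added length is $O(\bar st+\bar s/n)$. Since $t\le1$,

$$E\bar st\le Et+E(s^2-1)_+\le Et+\sqrt2\rho .$$

Also $E\bar s/n\le\rho^2$. ∎

### C.2 Proof of Theorem 4.3(iii)

The upper bound is part (i). For the lower bound, let $\Pi_0=N(0,I)$, under which $\theta_i\mid W\sim N(Y_i/2,1/2)$. An interval of length $\ell$ has posterior probability at most $F(\ell)=2\Phi(\ell/\sqrt2)-1$, which is concave on $[0,\infty)$. So (1) implies

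$$
E_{\Pi_0}F(\operatorname{len}(C))\ge1-\alpha=F(\ell_0),\qquad \ell_0=\sqrt2\,z_{1-\alpha/2}. \tag{7}
$$

Let $\Pi=N(0,I-\gamma S)$ with $\gamma\in(0,1]$. Let $X$ be the likelihood ratio of the marginal law of $W$ under $\Pi$ to that under $\Pi_0$. The eigenvalues of $S$ satisfy $\sum_l\lambda_l^2=\rho^2$, so

$$E_{\Pi_0}(X-1)^2=\prod_l(1-\gamma^2\lambda_l^2/4)^{-1/2}-1\le\gamma^2\rho^2/6 .$$

Define $H(x)=\inf_{\ell\ge0}\{x\ell-F(\ell)/F'(\ell_0)\}$ for $x\ge0$. This function is bounded, and it is twice continuously differentiable near 1 because $F''(\ell_0)<0$. Hence, for some $a=a(\alpha)$,

$$H(x)\ge H(1)+H'(1)(x-1)-a(x-1)^2\quad\text{for all }x\ge0.$$

Since $H(1)=\ell_0-F(\ell_0)/F'(\ell_0)$, inequality (7) gives

$$
E_\Pi\operatorname{len}(C)=E_{\Pi_0}[X\operatorname{len}(C)]\ge\frac{F(\ell_0)}{F'(\ell_0)}+E_{\Pi_0}H(X)\ge\ell_0-a\gamma^2\rho^2/6 .
$$

Under $\Pi$, the posterior covariance of $\mu$ is $(I-\gamma S)(2I-\gamma S)^{-1}\preceq\frac12(I-\gamma S/2)$. Because $n^{-1}\sum_ia_i'Sa_i=\rho^2$, the average posterior variance of the $\theta_i$ is at most $\frac12(1-\gamma\rho^2/2)$. Equal-tailed credible intervals and Jensen's inequality then give $L(\Pi)\le\ell_0(1-\gamma\rho^2/4)$. Therefore

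$$L^{AC}(\Pi)-L(\Pi)\ge\gamma\rho^2(\ell_0/4-a\gamma/6).$$

Take $\gamma$ small, depending only on $\alpha$. ∎

### C.3 Proof of Theorem 4.3(iv)

Let $h=(\log n)^{-1/2}$. Under $\Pi$, let the $\theta_i$ be i.i.d. on the lattice $h\mathbb Z$, with probabilities proportional to $e^{-\theta^2/2}$. Write $\phi_\sigma$ for the $N(0,\sigma^2)$ density. For $\sigma^2\ge1/2$, Poisson summation gives, uniformly in $t$,

$$
\sum_kh\,\phi_\sigma(kh-t)=1+O(e^{-\pi^2/h^2})=1+O(n^{-9}). \tag{8}
$$

Since $\phi_1(\theta)\phi_1(y-\theta)=\phi_{\sqrt2}(y)\phi_{1/\sqrt2}(\theta-y/2)$, the density of $Y_i$ is $\phi_{\sqrt2}(y)(1+O(n^{-9}))$, uniformly in $y$. The joint densities of $Y$ under $\Pi$ and $\Pi_0$ therefore have ratio $1+O(n^{-8})$. By (7) and Jensen's inequality,

$$L^{AC}(\Pi)\ge\ell_0-O(n^{-8}).$$

Now let $C_i$ be the convex hull of the lattice points in $Y_i/2\pm\ell_0/2$. By (8), the expected number of such points is $(\ell_0/h)(1+O(n^{-9}))$, and for large $n$ there is always at least one. Hence $E_\Pi|C_i|=\ell_0-h+O(n^{-9})$.

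With $Z_i=Y_i-\theta_i$, this interval covers exactly when $|\theta_i-Z_i|\le\ell_0$. Since $\theta_i-Z_i$ has the same law as $Y_i$, the coverage indicators are i.i.d. with mean $1-\alpha+O(n^{-9})$. Thus $E_\Pi\operatorname{sh}(C)=O(n^{-1/2})$, and Lemma C.1 gives

$$L(\Pi)\le\ell_0-h+O(n^{-1/2}).\qquad∎$$
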